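\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Fluctuations for tours and matchings in the plane]
{Fluctuations for the travelling salesman tour and the minimal matching of random points in the plane}
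\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Central Limit Theorem for the length of the shortest tour through $n$ independent random points in the plane, whose Law of Large Numbers is due to Beardwood, Halton and Hammersley (1959). We also show that the variance converges, and we find how its limit depends on the law of the points. Further Central Limit Theorems are obtained for the Steiner tree, the minimal matching, the independence number of the planar random geometric graph at every density, and the free energy of the two-dimensional Edwards-Anderson model at every temperature.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the limit law of some classical optimization problems for random points in the plane. For a finite family $P$ of points in $\R^2$, let $L(P)$ be the length of the shortest closed polygonal curve through all of them. Given independent points $X_1,X_2,\ldots$ with a common compactly supported law $\mu$, put
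$$
\cX_n\coloneqq\{X_1,\ldots,X_n\},\qquad L_n\coloneqq L(\cX_n).
$$
Let $\rho$ be the density of the absolutely continuous part of $\mu$. Beardwood, Halton and Hammersley \cite{BHH} proved that there is a constant $\kappa\in(0,\infty)$ such that
\begin{equation}\label{eq:BHH}
\frac{L_n}{\sqrt n}\to\kappa\int_{\R^2}\sqrt{\rho(y)}\,dy
\end{equation}
almost surely and in mean. With other positive constants, the same holds for the Steiner tree (the shortest connected network containing the points) and for the minimal matching; see \cite{SteeleBook}, \cite{Yukich}.

The most studied case is the uniform law on the unit square. There, Steele \cite{Steele81} showed that the variance $\V L_n$ is bounded, Rhee and Talagrand \cite{RT} proved that $L_n-\E L_n$ has sub-Gaussian tails, and Rhee \cite{Rhee91} gave a lower bound of the same type. Whether $L_n$ obeys a Central Limit Theorem (CLT) is a long-standing question, and so is its analogue for the minimal matching; see \cite{SteeleBook}, \cite{Yukich}, \cite{ChaICM}. To the best of our knowledge both have remained open. A CLT is known for the minimal spanning tree \cite{Alexander}, \cite{KestenLee} and, more generally, for stabilizing functionals \cite{PY01}. These are functionals for which the effect of inserting a point is determined by the points nearby. No such property is known for the optimal tour, and we shall not need one.

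We start instead from an idea of Kabluchko, L\"owe and Schubert \cite{KLS}, who found the fluctuations of the Ising partition function on Erd\H{o}s-R\'enyi graphs (see \cite{CKRZZ}, \cite{PS}, \cite{BM} for later work on that problem). They split off a sum of independent random variables and show that the rest has negligible variance. In one regime the sum is the first-order term of an orthogonal expansion, and in the others it is guessed. We use both devices, one inside the other.

The variance estimates in \cite{KLS} come from explicit covariances, which are not available here. Our substitute is the principle behind the theorem of Aizenman and Wehr \cite{AW} on the rounding of phase transitions in two dimensions: a Gaussian fluctuation of order $r$ cannot be bounded by a constant times the perimeter of a square of side $r$. Quantitative forms of this principle for spin systems, with iterated logarithms like ours, were given in \cite{Cha18} and \cite{DHP}.

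We write $|S|$ for the area of a set $S$. Our main result is the following.

\begin{theorem}\label{thm:tsp}
There is a constant $\sigma^2>\kappa^2/4$ with the following property. Suppose that the support $S$ of $\mu$ is compact, that $|S|>0$, and that $\rho>0$ almost everywhere on $S$. Then
$$
L_n-\E L_n\to\cN\left(0,\ \sigma^2|S|-\frac{\kappa^2}{4}\Big(\int_S\sqrt{\rho(y)}\,dy\Big)^2\right)
$$
in distribution. The limiting variance is positive, and $\V L_n$ converges to it. If the number of points is Poisson with mean $n$, the same holds with limiting variance $\sigma^2|S|$. All these statements also hold for the Steiner tree, with its own constants $\kappa$ and $\sigma$.
\end{theorem}

For a family $P$ with an even number of points, let $M(P)$ be the least total length of a perfect matching of $P$. This functional is harder to handle, because inserting a point changes a parity and may be felt far away. In the plane, the concentration bounds that we know of lose logarithmic factors \cite{Rhee94}, \cite{SteeleBook}. The next theorem shows in particular that the variance is bounded.

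\begin{theorem}\label{thm:match}
Let $\mu$ be the uniform law on the unit square. There is a constant $\tau^2\in(0,\infty)$ such that, as $n\to\infty$ through even integers, $\V M(\cX_n)\to\tau^2$ and
$$
M(\cX_n)-\E M(\cX_n)\to\cN(0,\tau^2)
$$
in distribution.
\end{theorem}

The method also applies to partition functions. Let $\Lambda_n=\{0,\ldots,n-1\}^2$, and let $(J_e)$ be i.i.d.\ couplings on the edges of $\Z^2$. Fix deterministic boundary values $s_x\in[-1,1]$, $x\notin\Lambda_n$, which may depend on $n$. The free energy of the Edwards-Anderson model at inverse temperature $\beta$ is
$$
F_n\coloneqq\frac1\beta\log\sum_{s\in\{-1,+1\}^{\Lambda_n}}\exp\Big(\beta\sum_{xy}J_{xy}s_xs_y\Big),
$$
where $xy$ runs over the edges that meet $\Lambda_n$. For $\beta=\infty$ we put $F_n=\max_s\sum_{xy}J_{xy}s_xs_y$. Variance bounds for such models go back to \cite{WA}. The closest limit theorem is Chatterjee's CLT for the random field Ising model \cite{Cha19}, whose proof uses the monotonicity of that model.

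\begin{theorem}\label{thm:EA}
Let $0<\beta\le\infty$. Suppose that $J_e$ is not almost surely constant and that $\E|J_e|^3<\infty$. Then there is $\sigma_\beta^2\in(0,\infty)$, not depending on the boundary values, such that $n^{-2}\V F_n\to\sigma_\beta^2$ and
$$
\frac{F_n-\E F_n}{n}\to\cN(0,\sigma_\beta^2)
$$
in distribution.
\end{theorem}

Our last example is the graph on a Poisson process of intensity $\lambda$ in $[0,n)^2$ in which points at distance at most $1$ are adjacent. Let $\alpha_n$ be its independence number. Below the percolation threshold, a CLT for $\alpha_n$ is known from \cite{PY05}.

\begin{theorem}\label{thm:rgg}
For every $\lambda>0$, the sequence $(\alpha_n-\E\alpha_n)/n$ converges in distribution to a non-degenerate centered normal law.
\end{theorem}

Section~\ref{sec:prep} contains a general variance bound on which everything else rests. Theorem~\ref{thm:tsp} is proved in Section~\ref{sec:tsp}, Theorem~\ref{thm:match} in Section~\ref{sec:match}, and Theorems~\ref{thm:EA} and~\ref{thm:rgg} in Section~\ref{sec:lattice}.

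\section{Technical Preparations}\label{sec:prep}

The letters $C$ and $c$ denote positive constants that may change from line to line. In Sections~\ref{sec:prep}--\ref{sec:match} they are absolute unless they carry a subscript.

We first recall two standard facts. If $Z\in L^2$ is a function of independent random elements $\omega_1,\ldots,\omega_m$, then
\begin{equation}\label{eq:ES}
\sum_i\V\big(\E[Z\mid\omega_i]\big)\le\V Z\le\sum_i\E\,\V(Z\mid\omega_j,\ j\ne i).
\end{equation}
These are the inequalities of Bessel and of Efron and Stein \cite{ES}. Next, let $T=\sum_iY_i$ be a finite sum of independent centered random variables, let $v=\V T$, and let $\xi$ be standard normal. If $\varphi''$ is $2$-Lipschitz, then Lindeberg's replacement of the $Y_i$ by Gaussian variables gives
\begin{equation}\label{eq:Lind}
|\E\varphi(T)-\E\varphi(\sqrt v\,\xi)|\le\frac{1+\E|\xi|^3}{3}\sum_i\E|Y_i|^3\le\sum_i\E|Y_i|^3 .
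\end{equation}

The first lemma says that a sum of many small independent terms can be nearly bounded only if its variance is small.

\begin{lemma}\label{lem:bounded}
In the situation of \eqref{eq:Lind} we have, for every $t\ge1$,
$$
v\le t^{-2}+2e^{8t^2}\Big(\E(|T|-1)_+^2+\sum_i\E|Y_i|^3\Big).
$$
\end{lemma}

\begin{proof}
The function $\varphi(x)=\int_1^2(|x|-u)_+^2\,du$ lies between $(|x|-2)_+^2$ and $(|x|-1)_+^2$, and $\varphi''$ is $2$-Lipschitz. By \eqref{eq:Lind}, the expression in brackets is at least $\E(\sqrt v|\xi|-2)_+^2$. If $v>t^{-2}$, this is at least
$$
v\,\E(|\xi|-2t)_+^2\ge v\,\P(2t+1\le|\xi|\le2t+2)\ge\tfrac12ve^{-8t^2}. \qedhere
$$
\end{proof}

Now let $R=2^k\ge16$ and $Q=\{0,\ldots,R-1\}^2$. For a power of two $r\le R$, let $\cQ_r$ be the partition of $Q$ into $(R/r)^2$ squares of side $r$. Let $\omega_x$, $x\in Q$, and $\omega_*$ be independent random elements, not necessarily identically distributed, and let $G\in L^3$ be a function of them. For $A\subset Q$ we write $\E_A$ for integration over $(\omega_x)_{x\in A}$ with all other variables fixed, and we put
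$$
D_AG\coloneqq G-\E_AG .
$$
For $r<s$, $p\in\cQ_s$ and $q\in\cQ_r$ with $q\subset p$, define
$$
Y_q\coloneqq\E_{p\setminus q}D_qG,\qquad T_p\coloneqq\sum_{q\subset p}Y_q .
$$
Given the variables outside $p$, the $Y_q$ are independent and centered. Their sum $T_p$ is the first-order term of $D_pG$, and the next lemma bounds the remainder.

\begin{lemma}\label{lem:hoeffding}
The variables $T_p$ and $D_pG-T_p$ are orthogonal, and
$$
\E(D_pG-T_p)^2\le\sum_{q\subset p}\E(D_qG)^2-\E(D_pG)^2 .
$$
\end{lemma}

\begin{proof}
The $\E_x$ are commuting orthogonal projections. They yield Hoeffding's orthogonal decomposition $G=\sum_{A\subset Q}G_A$, where $G_A=\prod_{x\in A}D_x\prod_{x\in Q\setminus A}\E_x\,G$. For $B\subset Q$, the variable $D_BG$ is the sum of those $G_A$ for which $A$ meets $B$. Let $N(A)$ be the number of squares $q\subset p$ of $\cQ_r$ that meet $A$. Then
$$
D_pG=\sum_{N(A)\ge1}G_A,\qquad T_p=\sum_{N(A)=1}G_A .
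$$
The two sides of the asserted inequality are therefore $\sum_{N(A)\ge2}\E G_A^2$ and $\sum_A(N(A)-1)_+\E G_A^2$.
\end{proof}

\begin{proposition}\label{prop:main}
Suppose that the following hold for some $K>0$.
\begin{itemize}
\item[(A1)] $\|D_xG\|_3\le K$ for all $x\in Q$.
\item[(A2)] For every $r$ and every $q\in\cQ_r$ there are a random variable $B_q$ that does not depend on $(\omega_x)_{x\in q}$ and a random variable $W_q\ge0$ with
$$
|G-B_q|\le Kr+W_q,\qquad\E W_q^2\le K^2r .
$$
\end{itemize}
Then
$$
\E(D_QG)^2\le\frac{CK^2R^2}{\log\log R}.
$$
\end{proposition}

\begin{proof}
We may take $K=1$. Let $q=\{x_1,\ldots,x_{r^2}\}\in\cQ_r$. In the identity
$$
D_qG=\sum_i\E_{\{x_1,\ldots,x_{i-1}\}}D_{x_i}G
$$
the summands, read backwards, are martingale differences of $L^3$-norm at most $1$. The inequalities of Burkholder and Minkowski give
\begin{equation}\label{eq:third}
\|D_qG\|_3\le Cr .
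\end{equation}
Since $D_qG=D_q(G-B_q)$, we also have $|D_qG|\le2r+W_q+\E_qW_q$, and so
\begin{equation}\label{eq:nearly}
\E(|D_qG|-2r)_+^2\le4r .
\end{equation}

Next we choose a scale at which the first-order term dominates. Put
$$
V(r)\coloneqq R^{-2}\sum_{q\in\cQ_r}\E(D_qG)^2 .
$$
By Lemma~\ref{lem:hoeffding} the function $V$ is non-increasing, and $V(1)\le1$ by (A1). Let $h=\lfloor\sqrt k\rfloor$. Among the scales $2^{jh}$, $0\le j\le h$, there are two consecutive ones, $r$ and $s=2^hr$, with $V(r)-V(s)\le1/h$. For these scales Lemma~\ref{lem:hoeffding} shows that
\begin{equation}\label{eq:pigeon}
R^{-2}\sum_{p\in\cQ_s}\E(D_pG-T_p)^2\le\frac1h .
\end{equation}

Fix $p\in\cQ_s$. By \eqref{eq:nearly} for $p$, and by \eqref{eq:third} and Jensen's inequality,
$$
\E(|T_p|-2s)_+^2\le2\E(D_pG-T_p)^2+8s,\qquad\sum_{q\subset p}\E|Y_q|^3\le Cs^2r .
$$
Apply Lemma~\ref{lem:bounded} to the variables $Y_q/(2s)$, conditionally on the variables outside $p$, and take expectations. This yields
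$$
\frac{\E T_p^2}{s^2}\le\frac4{t^2}+Ce^{8t^2}\left(\frac{\E(D_pG-T_p)^2}{s^2}+\frac1s+\frac rs\right).
$$
We average over the $(R/s)^2$ squares $p$. Using \eqref{eq:pigeon}, the orthogonality in Lemma~\ref{lem:hoeffding}, and $1/s\le r/s\le1/h$, we get
$$
V(R)\le V(s)\le\frac4{t^2}+\frac{Ce^{8t^2}}h .
$$
If $\log h\ge16$, the choice $t^2=(\log h)/16$ gives $V(R)\le C/\log h$. Otherwise the same bound follows from $V(R)\le1$. Finally, $\log h\ge c\log\log R$.
\end{proof}

\section{Proof of Theorem \ref{thm:tsp}}\label{sec:tsp}

\subsection{Method of proof}
We work first with a Poisson process $\cP$. As in Karp's dissection algorithm \cite{Karp}, we cut the plane into blocks $Q$, each containing a large but bounded expected number of points, and we write
$$
L(\cP)=\Delta+\hat L,\qquad\Delta\coloneqq\sum_QL(\cP\cap Q).
$$
The term $\Delta$ is a sum of independent variables. The remainder $\hat L$ need not be small, but we shall see that its variance is.

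The reason is a cancellation. Let $q\subset Q$ be a square of side $r$. Up to an error of order $r$, both $L(\cP)$ and $L(\cP\cap Q)$ depend on the points in $q$ only through the summand $L(\cP\cap q)$. In their difference this summand drops out, which gives condition (A2).

Throughout this section, $L$ is either the tour length or the length of the Steiner tree. Point families may have repetitions, and $\#P$ is the number of points of $P$. Squares have the form $[y_1,y_1+r)\times[y_2,y_2+r)$. The upper right corner of a square $q$ is called $z_q$, so that $z_q\notin q$. We put $I=[0,1)^2$. The distance from $y$ to $P$ is $d(y,P)$, with the conventions $d(y,\emptyset)=0$ and $L(\emptyset)=0$.

\subsection{Deterministic bounds}
Clearly $L$ is translation invariant and homogeneous of degree one, and
\begin{equation}\label{eq:insert}
0\le L(P\cup\{y\})-L(P)\le2d(y,P).
\end{equation}
Let $P\subset I$ with $\#P\ge2$. For $y\in P$ let $d_y$ be the distance from $y$ to the other points of $P$. If $d_y>0$, let $q_y$ be the largest dyadic subsquare of $I$ that contains $y$ and no other point of $P$. These squares are disjoint, and the parent of $q_y$ contains a second point. Hence
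\begin{equation}\label{eq:nn}
d_y^2\le8|q_y|,\qquad\sum_{y\in P}d_y^2\le8 .
\end{equation}
Removing repeatedly a point with the smallest $d_y$, we deduce that
\begin{equation}\label{eq:growth}
L(P)\le12\sqrt{\#P},\qquad P\subset I .
\end{equation}
The next lemma is the classical patching argument; compare \cite{Karp}.

\begin{lemma}\label{lem:patch}
For every finite $P$ and every square $q$ of side $r$,
$$
\big|L(P\cup\{z_q\})-L(P\cap q)-L((P\setminus q)\cup\{z_q\})\big|\le16r .
$$
\end{lemma}

\begin{proof}
Join optimal solutions for $(P\cap q)\cup\{z_q\}$ and $(P\setminus q)\cup\{z_q\}$ at $z_q$. By \eqref{eq:insert}, the expression inside the absolute value is at most $3r$.

For the other direction, take an optimal tour of $P\cup\{z_q\}$. It meets $\partial q$, so off $\partial q$ it consists of finitely many inner and outer excursions with endpoints on $\partial q$. The inner excursions together with $\partial q$ form a connected multigraph whose vertices of odd degree all lie on $\partial q$. Doubling every second arc between consecutive odd vertices makes the multigraph Eulerian. Thus $L(P\cap q)$ is at most the length of the inner excursions plus $8r$. In the same way, $L((P\setminus q)\cup\{z_q\})$ is at most the length of the outer excursions plus $8r$.

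For the Steiner tree it suffices to add $\partial q$ to the inner and to the outer part of an optimal tree.
\end{proof}

\subsection{Estimate for the variance}
We begin with a single block.

\begin{proposition}\label{prop:block}
Let a square $Q$ be divided into $R^2$ congruent cells, where $R\ge16$ is a power of two. Let $\cP$ be a Poisson process whose intensity measure is finite, has compact support, and gives every cell a mass in $[a,b]\subset(0,\infty)$. Then
$$
\E\,\V\big(L(\cP)-L(\cP\cap Q)\mid\cP\setminus Q\big)\le\frac{C_{a,b}|Q|}{\log\log R}+12\,\E\,d(z_Q,\cP)^2 .
$$
\end{proposition}

\begin{proof}
Rescale so that the cells are unit squares. Put $\omega_x=\cP\cap x$ for each cell $x$, put $\omega_*=\cP\setminus Q$, and let
$$
P_1=\cP\cup\{z_Q\},\qquad P_2=(\cP\cap Q)\cup\{z_Q\},\qquad G=L(P_1)-L(P_2).
$$
For $y$ in the closure of $Q$ and $t\le\sqrt2R$, the disc of radius $t$ around $y$ contains at least $ct^2-C$ cells. Each cell is empty with probability at most $e^{-a}$, independently of the others. The two distances below never exceed $\sqrt2R$, so for every cell $x$
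\begin{equation}\label{eq:dist}
\|d(y,P_2\setminus x)\|_3\le C_a,\qquad\|d(y,\cP\cap Q)\|_3\le C_a .
\end{equation}

Inserting the points of a cell $x$ one at a time, we find from \eqref{eq:insert} that
$$
0\le L(P_i)-L(P_i\setminus x)\le2\,\#\omega_x\,\big(d(z_x,P_2\setminus x)+\sqrt2\big),\qquad i=1,2 .
$$
The two random factors on the right are independent. Hence $G$ is within $C_{a,b}$ in $L^3$ of a variable that does not depend on $\omega_x$, and (A1) follows.

Let $q$ be a dyadic subsquare of $Q$ of side $r$. As $P_i\cap q=\cP\cap q$, Lemma~\ref{lem:patch} and \eqref{eq:insert} give
$$
\big|L(P_i)-L(\cP\cap q)-L((P_i\setminus q)\cup\{z_q\})\big|\le16r+2d(z_q,P_2),\qquad i=1,2 .
$$
Subtracting, we obtain $|G-B_q|\le32r+4d(z_q,P_2)$ with
$$
B_q=L((P_1\setminus q)\cup\{z_q\})-L((P_2\setminus q)\cup\{z_q\}).
$$
In view of \eqref{eq:dist}, this is (A2). Proposition~\ref{prop:main} now shows that $\E(D_QG)^2\le C_{a,b}R^2/\log\log R$. Finally, $G$ differs from $L(\cP)-L(\cP\cap Q)$ by at most $2d(z_Q,\cP)+2d(z_Q,\cP\cap Q)$, and the last term is controlled by \eqref{eq:dist}.
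\end{proof}

Let $\cU_t$ denote the Poisson process on $I$ with constant intensity $t$.

\begin{lemma}\label{lem:uniform}
Let $\lambda\ge256$, let $m\ge1$ be an integer, and let $t=m^2\lambda$. Divide $I$ into $m^2$ congruent blocks $Q$. Then
\begin{equation}\label{eq:uniform}
\V\Big(L(\cU_t)-\sum_QL(\cU_t\cap Q)\Big)\le\frac C{\log\log\lambda}=:\eps(\lambda)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose the power of two $R$ with $R^2\le\lambda<4R^2$, so that the cells have mass in $[1,4]$. We have $\E\,d(z_Q,\cU_t)^2\le C/t=C|Q|/\lambda$. Now combine the upper bound in \eqref{eq:ES} with Proposition~\ref{prop:block}.
\end{proof}

We turn to a general $\mu$ as in Theorem~\ref{thm:tsp}. By scaling we may assume that $S\subset(0,1)^2$. Let $N$ be Poisson with mean $n$ and independent of $(X_i)$. Then $\cP_n\coloneqq\cX_N$ is a Poisson process with intensity $n\mu$. For $0<a<1$ put
$$
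S_a\coloneqq\big\{y\in I:\ a\le\mu(q)/|q|\le1/a\text{ for all dyadic squares }q\subset I\text{ containing }y\big\}.
$$
Then $S_a\subset S$. By Lebesgue's differentiation theorem, $\mu(q)/|q|\to\rho(y)\in(0,\infty)$ as $q$ shrinks to $y$, for almost every $y\in S$. Hence $|S\setminus S_a|\to0$ as $a\to0$.

Fix $a$ and a power of two $R\ge16$, and let $n$ be large. The \emph{cells} are now the dyadic squares with area in $[1/n,4/n)$, and the \emph{blocks} are the dyadic squares whose side is $R$ times as long. A block is \emph{good} if each of its cells meets $S_a$. Let $A_n$ be the union of the good blocks, and put
$$
\Delta_n\coloneqq\sum_{Q\text{ good}}L(\cP_n\cap Q).
$$
A density point of $S_a$ lies in $A_n$ for all large $n$. A point of $I\setminus S_a$ lies in a dyadic square disjoint from $S_a$, and hence outside $A_n$ for all large $n$. Therefore
\begin{equation}\label{eq:An}
\mathbf 1_{A_n}\to\mathbf 1_{S_a}\quad\text{almost everywhere.}
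\end{equation}

\begin{proposition}\label{prop:general}
We have
$$
\limsup_{n\to\infty}\V\big(L(\cP_n)-\Delta_n\big)\le\frac{C_a}{\log\log R}+32\,|S\setminus S_a| .
$$
\end{proposition}

\begin{proof}
We use \eqref{eq:ES} with one coordinate for each good block and one more for $\cP_n\setminus A_n$.

The cells of a good block $Q$ have mass in $[a,4/a]$. Every dyadic square $q$ containing the upper right cell of $Q$ meets $S_a$, so
$$
\P\big(d(z_Q,\cP_n)^2>2|q|\big)\le e^{-an|q|}.
$$
Summing over these $q$ gives $\E\,d(z_Q,\cP_n)^2\le C_a/n\le C_a|Q|/R^2$. By Proposition~\ref{prop:block}, the good blocks together contribute at most $C_a/\log\log R$.

For the last coordinate we use the Poincar\'e inequality and the Mecke formula for a Poisson process $\cP$; see \cite[Theorems 18.7 and 4.1]{LP}. Together they state that $\V f(\cP)\le\E\sum_{y\in\cP}(f(\cP)-f(\cP-y))^2$, where $\cP-y$ is $\cP$ with one copy of $y$ removed. By \eqref{eq:insert} and \eqref{eq:nn}, the contribution is at most $32\,\E|O_n|$, where $O_n$ is the union of the squares $q_y$, $y\in\cP_n\setminus A_n$, formed with respect to $\cP_n$.

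Let $y'\in I$. If $y'\notin S$, only finitely many dyadic squares containing $y'$ have positive mass. With probability tending to one, each of them contains at least two points. So $\P(y'\in O_n)\to0$.

If $y'$ lies in a good block $Q$ and $y'\in q_y$ with $y\notin A_n$, then $Q\subset q_y$ and $Q$ contains no point of $\cP_n$. So in this case $\P(y'\in O_n)\le e^{-aR^2}$. By \eqref{eq:An} and Fatou's lemma, $\limsup_n\E|O_n|\le|S\setminus S_a|+e^{-aR^2}$, and the assertion follows.
\end{proof}

\subsection{Variances and covariances}
Put
$$
v(\lambda)\coloneqq\V L(\cU_\lambda),\qquad w(\lambda)\coloneqq\lambda^{-1/2}\Cov\big(L(\cU_\lambda),\#\cU_\lambda\big).
$$
Conditioning on $\#\cU_\lambda$ and using \eqref{eq:growth}, we see that $v$ and $w$ are continuous and that
\begin{equation}\label{eq:deriv}
\frac d{d\lambda}\E L(\cU_\lambda)=\frac{w(\lambda)}{\sqrt\lambda}.
\end{equation}

\begin{lemma}\label{lem:limits}
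As $\lambda\to\infty$, we have $w(\lambda)\to\kappa/2$, and $v(\lambda)$ tends to a finite limit $\sigma^2>\kappa^2/4$.
\end{lemma}

\begin{proof}
By scaling, the sum over the blocks in \eqref{eq:uniform} has variance $v(\lambda)$, and its covariance with $t^{-1/2}\#\cU_t$ is $w(\lambda)$. Hence, for all $m$,
$$
\big|\sqrt{v(m^2\lambda)}-\sqrt{v(\lambda)}\big|\le\eps(\lambda),\qquad|w(m^2\lambda)-w(\lambda)|\le\eps(\lambda).
$$
Fix $\lambda$, let $t\to\infty$, and take $m=\lfloor\sqrt{t/\lambda}\rfloor$. Then $t/m^2\to\lambda$ from above. By continuity,
$$
\limsup_{t\to\infty}\big|\sqrt{v(t)}-\sqrt{v(\lambda)}\big|\le\eps(\lambda),
$$
and likewise for $w$. Since $\eps(\lambda)\to0$, both functions have finite limits. By \eqref{eq:BHH} and \eqref{eq:growth} we have $\E L(\cU_\lambda)\sim\kappa\sqrt\lambda$. So \eqref{eq:deriv} identifies the limit of $w$ as $\kappa/2$.

For the strict inequality let $\cU=\cU_{m^2}$ and $H=mL(\cU)-\frac\kappa2\#\cU$. Then $m^{-2}\V H\to\sigma^2-\kappa^2/4$. Divide $I$ into $m^2$ squares $Q$. The numbers $N_Q=\#(\cU\cap Q)$ are independent and Poisson with mean $1$. Lemma~\ref{lem:patch}, \eqref{eq:insert} and \eqref{eq:growth} give
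$$
mL(\cU)-mL(\cU\setminus Q)\le12\sqrt{N_Q}+16+2m\,d(z_Q,\cU\setminus Q).
$$
The last term is independent of $N_Q$ and has bounded expectation. Therefore
\begin{equation}\label{eq:pos}
\E[H\mid N_Q=j]-\E[H\mid N_Q=0]\le12\sqrt j+C-\frac{\kappa j}2 .
\end{equation}
Fix an even $j$ for which the right-hand side is at most $-1$. Then $\V(\E[H\mid N_Q])\ge\P(N_Q=0)\P(N_Q=j)=e^{-2}/j!$. The lower bound in \eqref{eq:ES} and Jensen's inequality give $m^{-2}\V H\ge e^{-2}/j!$.
\end{proof}

\begin{lemma}\label{lem:moments}
Fix $a$ and $R$. Put $\lambda_n(y)=n|Q|\rho(y)$, where $|Q|$ is the area of a block. Then $aR^2\le\lambda_n\le4R^2/a$ almost everywhere on $S_a$, and
\begin{align*}
\V\Delta_n&=\int_{S_a}v(\lambda_n(y))\,dy+o(1),\\
n^{-1/2}\Cov(\Delta_n,N)&=\int_{S_a}w(\lambda_n(y))\sqrt{\rho(y)}\,dy+o(1).
\end{align*}
\end{lemma}

\begin{proof}
The bounds on $\lambda_n$ hold because $a\le\rho\le1/a$ almost everywhere on $S_a$. For $y\in A_n$, let $\cP_{n,y}$ be the restriction of $\cP_n$ to the block of $y$, rescaled to $I$. By independence of the blocks and by scaling,
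\begin{align*}
\V\Delta_n&=\int_{A_n}\V L(\cP_{n,y})\,dy,\\
n^{-1/2}\Cov(\Delta_n,N)&=(n|Q|)^{-1/2}\int_{A_n}\Cov\big(L(\cP_{n,y}),\#\cP_{n,y}\big)\,dy .
\end{align*}
For almost every $y\in S_a$, Lebesgue's differentiation theorem shows that the intensity measures of $\cP_{n,y}$ and $\cU_{\lambda_n(y)}$ differ by $o(1)$ in total variation. So the two processes can be coupled to agree with probability $1-o(1)$. Their total intensities are at most $4R^2/a$, so by \eqref{eq:growth} their lengths and numbers of points have bounded moments of all orders. The claim follows from \eqref{eq:An} and bounded convergence.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:tsp}}\label{sec:complete}
Fix $\theta_1,\theta_2\in\R$. The variable
$$
\theta_1(\Delta_n-\E\Delta_n)+\theta_2\frac{N-n}{\sqrt n}
$$
is a sum of at most $2n$ independent centered terms. There is one term for each good block, and $\#(\cP_n\setminus A_n)$ can be split into $n$ Poisson variables of mean at most $1$. For fixed $a$ and $R$, each term has third absolute moment $O(n^{-3/2})$. By \eqref{eq:Lind}, the characteristic function of the sum differs by $o(1)$ from that of a centered normal law with the same variance.

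Now let $n\to\infty$, then $R\to\infty$, and then $a\to0$. Proposition~\ref{prop:general} and Lemmas~\ref{lem:limits} and~\ref{lem:moments} show that
\begin{equation}\label{eq:joint}
\Big(L_N-\E L_N,\ \frac{N-n}{\sqrt n}\Big)\to(\xi,\zeta)
\end{equation}
in distribution and with convergence of second moments. Here $(\xi,\zeta)$ is a centered Gaussian vector with
$$
\V\xi=\sigma^2|S|,\qquad\V\zeta=1,\qquad\Cov(\xi,\zeta)=b\coloneqq\frac\kappa2\int_S\sqrt{\rho(y)}\,dy .
$$
This proves the Poisson case.

To fix the number of points we use the quadratic Wasserstein distance $\cW_2$. Convergence in $\cW_2$ is equivalent to weak convergence together with convergence of second moments. By \eqref{eq:insert}, \eqref{eq:nn} and exchangeability, $\E(L_{m+1}-L_m)^2\le32/(m+1)$. Hence, for fixed $\eta>0$ and large $n$,
$$
\|L_m-L_n\|_2\le8\eta\qquad\text{whenever }|m-n|\le\eta\sqrt n .
$$
Condition on the event $|N-n|\le\eta\sqrt n$, which is independent of $(X_i)$. The conditional law of $L_N-\E L_N$ is within $8\eta$ of the law of $L_n-\E L_N$ in $\cW_2$. The squares of the variables in \eqref{eq:joint} are uniformly integrable, so this conditional law converges in $\cW_2$ to the law of $\xi$ given $|\zeta|\le\eta$. Since $\xi-b\zeta$ is independent of $\zeta$, the latter law is within $b\eta$ of $\cN(0,\sigma^2|S|-b^2)$.

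Letting $\eta\to0$, we see that $L_n-\E L_N$ converges in $\cW_2$ to this normal law. In particular $\E L_n-\E L_N\to0$, and the variances converge. Finally, $b^2\le\kappa^2|S|/4$ by the Cauchy-Schwarz inequality, so the limiting variance is positive by Lemma~\ref{lem:limits}. \hfill$\Box$

\section{Proof of Theorem \ref{thm:match}}\label{sec:match}

\subsection{Method of proof}
For the matching, the outside of a square feels the parity of the number of points inside it. We therefore condition on the parities of all cells, after which Proposition~\ref{prop:main} applies. We then show that the parities themselves carry little variance. The point is that the parities of two adjacent cells can be changed together by moving a single point a very short distance.

By the triangle inequality, $M$ is $1$-Lipschitz in the position of each point, and
\begin{equation}\label{eq:Msub}
|M(P\cup P')-M(P)|\le M(P')
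\end{equation}
for even families $P$ and $P'$. (For the lower bound, superimpose matchings of $P\cup P'$ and of $P'$. This produces paths that pair up the points of $P$.) In particular, adding a double point does not change $M$.

Let $P^z$ be $P$ if $\#P$ is even, and $P\cup\{z\}$ otherwise. For a square $q$ put
$$
M_q(P)\coloneqq M\big((P\cap q)^{z_q}\big).
$$
For even $P\subset I$ we have $M_I(P)=M(P)\le12\sqrt{\#P}$ by \eqref{eq:growth}, and one further point changes $M_I$ by at most $\sqrt2$.

\begin{lemma}\label{lem:Mpatch}
For every even family $P$ and every square $q$ of side $r$,
$$
\big|M(P)-M_q(P)-M\big((P\setminus q)^{z_q}\big)\big|\le8r .
$$
\end{lemma}

\begin{proof}
Combining the two smaller matchings shows that the expression inside the absolute value is at most $0$. Conversely, take an optimal matching of $P$. Cut each edge that has exactly one endpoint in $q$ at a point of $\partial q$. The number of cut points has the parity of $\#(P\cap q)$. Add $z_q$ to them if this number is odd, and pair them along $\partial q$ at cost at most $4r$. Using this pairing once on each side gives matchings of $(P\cap q)^{z_q}$ and $(P\setminus q)^{z_q}$ of total length at most $M(P)+8r$.
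\end{proof}

\subsection{Estimate for the variance}

\begin{lemma}\label{lem:parity}
Divide $I$ into $\ell^2$ congruent cells, and let $\cU=\cU_{\ell^2u}$ with $u\ge1$. Let $\pi$ be the vector of the parities of the numbers of points in the cells. Then $\psi(\pi)\coloneqq\E[M_I(\cU)\mid\pi]$ satisfies
$$
\V\psi(\pi)\le C\left(\frac1{u^2}+\frac{u^2}{\ell^2}\right).
$$
\end{lemma}

\begin{proof}
Suppose first that $\pi$ and $\pi'$ differ exactly in two adjacent cells. We claim that
\begin{equation}\label{eq:flip}
|\psi(\pi)-\psi(\pi')|\le\frac C{\ell u}.
\end{equation}
Let $j$ be the number of points in the two cells. The event that $j\ge1$ and that the two parities take prescribed values has probability at least $c$. Hence the conditional expectations of $j$ and of $1/(j+1)$ on this event are at most $Cu$ and $C/u$.

On $\{j\ge1\}$, take the point in the two cells that is closest to their common side, and reflect it in that side. This is a measure preserving involution which changes both parities. Given the numbers of points in the two cells, it moves the point by $2/(\ell(j+1))$ on average. Thus
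$$
\big|\E[M_I(\cU)\mid\pi,\ j\ge1]-\E[M_I(\cU)\mid\pi',\ j\ge1]\big|\le\frac C{\ell u}.
$$
The value $j=0$ is possible only if both parities are even, and then it has conditional probability at most $4e^{-2u}$. In that case, emptying the two cells changes $M_I$ by at most $Cj/\ell$, by \eqref{eq:Msub}. So dropping the condition $j\ge1$ changes each of the two expectations by at most $Cue^{-2u}/\ell$. This proves \eqref{eq:flip}.

Suppose next that $\pi$ and $\pi'$ differ only in the upper right cell $x$. Moving the points of $x$ to $z_I$ shows that $|M_I(\cU)-M_I(\cU\setminus x)|\le\sqrt2\,\#(\cU\cap x)/\ell$. Hence $|\psi(\pi)-\psi(\pi')|\le Cu/\ell$.

Now number the cells along a path of adjacent cells that ends in $x$, and put $s_i=\pi_1+\dots+\pi_i\bmod2$. Regard $\psi$ as a function of $(s_i)$. Changing $s_i$ alone changes $\pi_i$ and $\pi_{i+1}$ if $i<\ell^2$, and only the parity of $x$ if $i=\ell^2$. So it changes $\psi$ by at most $\delta_i$, where $\delta_i=C/(\ell u)$ for $i<\ell^2$ and $\delta_{\ell^2}=Cu/\ell$.

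The $\pi_i$ are independent with $\P(\pi_i=1)=(1-e^{-2u})/2$. Thus $(s_i)$ is a Markov chain, and two copies started from different states can be coupled so that they differ after $k$ steps with probability $e^{-2uk}$. The $i$-th increment of the Doob martingale of $\psi$ is therefore at most $\sum_{k\ge i}e^{-2u(k-i)}\delta_k$ in absolute value. Young's inequality gives $\V\psi(\pi)\le(1-e^{-2})^{-2}\sum_i\delta_i^2$, as required.
\end{proof}

\begin{proposition}\label{prop:Muniform}
For all sufficiently large $\lambda$ and all integers $m\ge1$, with $t=m^2\lambda$ and $I$ divided into $m^2$ congruent blocks $Q$,
$$
\V\Big(M_I(\cU_t)-\sum_QM_Q(\cU_t)\Big)\le\frac C{\log\log\lambda}.
$$
\end{proposition}

\begin{proof}
Choose the power of two $R$ for which $u=\lambda/R^2$ lies in $[\lambda^{1/5},4\lambda^{1/5})$. Divide each block into $R^2$ cells of side $h=1/(mR)$. Let $\pi$ be the vector of the parities of all cells, and write $\Delta=\sum_QM_Q(\cU_t)$.

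Given $\pi$, the point families in the cells are independent. Fix a block $Q$ and a dyadic subsquare $q$ of $Q$ consisting of $r^2$ cells. Apply Lemma~\ref{lem:Mpatch} to $\cU_t^{z_I}$ and to $(\cU_t\cap Q)^{z_Q}$, and subtract. The term $M_q(\cU_t)$ cancels. So $G=M_I(\cU_t)-M_Q(\cU_t)$ is within $16rh$ of a function of $\cU_t\setminus q$ and $\pi$. Under the conditional law this gives (A2), and the case $r=1$ gives (A1), both with $K=32h$. By Proposition~\ref{prop:main} and \eqref{eq:ES},
$$
\V\big(M_I(\cU_t)-\Delta\mid\pi\big)\le\frac{Cm^2h^2R^2}{\log\log R}\le\frac C{\log\log\lambda}.
$$
Lemma~\ref{lem:parity} with $\ell=mR$ shows that $\E[M_I(\cU_t)\mid\pi]$ has variance at most $C\lambda^{-2/5}$. The same bound holds for $\E[\Delta\mid\pi]$, by Lemma~\ref{lem:parity} with $\ell=R$, scaling, and independence of the blocks. The law of total variance completes the proof.
\end{proof}

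\subsection{Completing the proof of Theorem \ref{thm:match}}
Define $v$ and $w$ with $M_I$ in place of $L$, and let $\kappa$ now be the constant in the Law of Large Numbers for the matching. The proof of Lemma~\ref{lem:limits} applies again. Proposition~\ref{prop:Muniform} replaces \eqref{eq:uniform}, and \eqref{eq:pos} holds for even $j$ by \eqref{eq:Msub}. Thus $w(\lambda)\to\kappa/2$ and $v(\lambda)\to\sigma^2$, with $\tau^2\coloneqq\sigma^2-\kappa^2/4>0$. In particular $v$ is bounded.

Fix $0<\eta\le1/2$ and let $q=[1-\eta,1)^2$, so that $z_q=z_I$. Put
$$
e_n=\E M_I(\cU_n),\qquad N'=\#(\cU_n\setminus q),\qquad\zeta_n=\frac{N'-\E N'}{\sqrt n}.
$$
For fixed $\lambda$, take $m=\lfloor\sqrt{n/\lambda}\rfloor$ and $\Delta=\sum_QM_Q(\cU_n)$. Then $\V\Delta\to v(\lambda)$. Also $\Cov(\Delta,\zeta_n)\to(1-\eta^2)w(\lambda)$, because only $O(m)$ blocks meet $\partial q$. As in Section~\ref{sec:complete}, \eqref{eq:Lind} and Proposition~\ref{prop:Muniform} show that
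\begin{equation}\label{eq:Mjoint}
\big(M_I(\cU_n)-e_n,\ \zeta_n\big)\to(\xi,\zeta)
\end{equation}
in distribution and with second moments. The limit is centered Gaussian with $\V\xi=\sigma^2$, $\V\zeta=1-\eta^2$ and $\Cov(\xi,\zeta)=(1-\eta^2)\kappa/2$.

Take $\cX_n$ and $\cU_n$ independent, and let $\cY_n=(\cX_n\setminus q)\cup(\cU_n\cap q)$. The law of $\cY_n$ has density
$$
\frac{\P(\Poi(n\eta^2)=k)\big|_{k=n-N'}}{\P(\Poi(n)=n)}=\frac1\eta e^{-\zeta_n^2/(2\eta^2)}+o(1)
$$
with respect to the law of $\cU_n$. The error is uniform, by the local limit theorem for the Poisson law. By \eqref{eq:Mjoint} and uniform integrability, $M_I(\cY_n)-e_n$ converges in $\cW_2$ to the law of $\xi$ under the weight $\eta^{-1}e^{-\zeta^2/(2\eta^2)}$. Since $\xi-\kappa\zeta/2$ is independent of $\zeta$, this law is
\begin{equation}\label{eq:tilted}
\cN\Big(0,\ \sigma^2-\frac{\kappa^2}4(1-\eta^2)^2\Big).
\end{equation}

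It remains to compare $\cY_n$ with $\cX_n$. Because $z_q=z_I$ and double points can be removed, Lemma~\ref{lem:Mpatch} gives $|M_I(P)-M_q(P)-M_I(P\setminus q)|\le8\eta$ for every $P\subset I$. Hence
$$
|M_I(\cX_n)-M_I(\cY_n)|\le16\eta+|M_q(\cX_n)-M_q(\cU_n)| .
$$
Now $\V M_q(\cU_n)=\eta^2v(n\eta^2)\le C\eta^2$. The density of the law of $\cX_n\cap q$ with respect to that of $\cU_n\cap q$ is at most
$$
\frac{\max_k\P(\Poi(n(1-\eta^2))=k)}{\P(\Poi(n)=n)}\le C .
$$
So both $M_q(\cX_n)$ and $M_q(\cU_n)$ are within $C\eta$ of $\E M_q(\cU_n)$ in $L^2$, and $\|M_I(\cX_n)-M_I(\cY_n)\|_2\le C\eta$. Letting $\eta\to0$ in \eqref{eq:tilted}, we conclude that $M_I(\cX_n)-e_n\to\cN(0,\tau^2)$ in $\cW_2$. For even $n$ we have $M_I(\cX_n)=M(\cX_n)$, and the theorem follows. \hfill$\Box$

\section{Proof of Theorem \ref{thm:EA} and Theorem \ref{thm:rgg}}\label{sec:lattice}

Both theorems are instances of one lemma. Let $F_n\in L^3$ be a function of independent random elements $(\omega_x)_{x\in\Lambda_n}$. For every lattice square $q\subset\Lambda_n$, let $F(q)\in L^3$ be a function of $(\omega_x)_{x\in q}$ whose law depends only on the side of $q$.

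\begin{lemma}\label{lem:lattice}
Suppose that there is a constant $K$ such that the following holds for all $n$, all squares $q\subset Q\subset\Lambda_n$, and both $H=F_n$ and $H=F(Q)$. We have $\|D_xH\|_3\le K$ for all $x$, and
$$
|H-F(q)-B|\le Kr+W,\qquad\E W^2\le K^2r,
$$
where $r$ is the side of $q$, for some $W\ge0$ and some $B$ that does not depend on $(\omega_x)_{x\in q}$. Then $n^{-2}\V F_n$ has a finite limit $\sigma^2$, which is determined by the laws of the $F(q)$, and $(F_n-\E F_n)/n\to\cN(0,\sigma^2)$ in distribution.
\end{lemma}

\begin{proof}
Fix a power of two $R\ge16$. Place $\lfloor n/R\rfloor^2$ disjoint squares $Q$ of side $R$ in $\Lambda_n$, and let $\Delta=\sum_QF(Q)$. Each difference $F_n-F(Q)$ satisfies (A1) and (A2) with the constant $2K$. At most $2nR$ sites are not covered. So \eqref{eq:ES} and Proposition~\ref{prop:main} give
$$
n^{-2}\V(F_n-\Delta)\le\frac{CK^2}{\log\log R}+\frac{2K^2R}n .
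$$
The summands of $\Delta$ are i.i.d. Hence $(\Delta-\E\Delta)/n\to\cN(0,\sigma_R^2)$ in $\cW_2$, where $\sigma_R^2=R^{-2}\V F(Q)$. It follows that
$$
\limsup_{n\to\infty}\cW_2\Big(\frac{F_n-\E F_n}n,\ \cN(0,\sigma_R^2)\Big)\le\frac{CK}{\sqrt{\log\log R}} .
$$
Thus $(\sigma_R)$ is a Cauchy sequence, and the claim holds with its limit $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EA}]
Assign every edge that meets $\Lambda_n$ to one of its endpoints in $\Lambda_n$, and let $\omega_x$ consist of the couplings assigned to $x$. Let $F(q)$ be the free energy of the spins in $q$, formed with the edges that have both endpoints in $q$. All these free energies are $1$-Lipschitz in each coupling, which gives the bound on $D_xH$.

Let $\partial q$ be the set of the $4r$ edges leaving $q$. Setting their couplings to zero splits the system into two parts. Hence
\begin{equation}\label{eq:EAsplit}
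|H-F(q)-B|\le\sum_{e\in\partial q}|J_e|,
\end{equation}
where $B$ involves only edges that do not meet $q$. The right-hand side has mean $4r\E|J_e|$ and variance at most $4r\E J_e^2$. So Lemma~\ref{lem:lattice} applies.

It remains to show that the limiting variance is positive. Take $a\ne b$ in the support of $J_e$, and a square $Q$ of even side $R$. We claim that there are two assignments of the values $a,b$ to the edges inside $Q$ whose free energies $F(Q)$ differ by at least $cR^2$, where $c>0$ depends only on $a$, $b$ and $\beta$. For $\beta<\infty$ we use the high temperature expansion
$$
e^{\beta F(Q)}=2^{R^2}\prod_e\cosh(\beta J_e)\sum_\Gamma\prod_{e\in\Gamma}\tanh(\beta J_e),
$$
where $\Gamma$ runs over the edge sets in which all degrees are even.

If $|a|<|b|$, compare the two constant assignments. The lattice is bipartite, so each $\Gamma$ has an even number of edges. The sum over $\Gamma$ is therefore at least as large for $b$ as for $a$, and the product of the hyperbolic cosines gives the claim. For $\beta=\infty$ the two free energies are $|a|$ and $|b|$ times the number of edges.

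If $b=-a<0$, cover the sites of $Q$ by $R^2/4$ vertex-disjoint plaquettes. Compare the constant assignment $a$ with the one in which exactly one edge of each of these plaquettes carries $-a$. Put $t=\tanh(\beta a)$, and group the sets $\Gamma$ into orbits under symmetric differences with the plaquettes. The sum over an orbit factorizes. Each plaquette contributes a factor $t^j+t^{4-j}$ for the first assignment and $\pm(t^j-t^{4-j})$ for the second, with some $j\in\{0,1,2\}$. So the ratio of the two partition functions is at most $((1-t^4)/(1+t^4))^{R^2/4}$. For $\beta=\infty$, each of the plaquettes has an unsatisfied edge and lowers the maximum by at least $2a$. This proves the claim.

Fix an even $R$ with $cR^2\ge8R\E|J_e|+3$. By \eqref{eq:EAsplit}, the conditional expectation of $F_n$ given the couplings inside $Q$ is within $4R\E|J_e|$ of $F(Q)$ plus a constant. Its values on small neighbourhoods of the two assignments therefore differ by at least $1$. These neighbourhoods have positive probability, so its variance is bounded below, uniformly in $n$ and $Q$. Summing over disjoint squares $Q$ by means of \eqref{eq:ES} gives $\liminf_nn^{-2}\V F_n>0$.
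\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rgg}]
Let $\cP$ be the Poisson process, and let $\alpha(P)$ denote the independence number of the graph on $P$. Identify sites with unit cells, and put $\omega_x=\cP\cap x$, $F_n=\alpha(\cP)$ and $F(q)=\alpha(\cP\cap q)$. Inserting a point increases $\alpha$ by $0$ or $1$, which gives the bound on $D_xH$. For $P\subset\cP$, the quantity $|\alpha(P)-\alpha(P\cap q)-\alpha(P\setminus q)|$ is at most the number of points of $\cP$ in the outermost layer of cells of $q$. This number is Poisson with mean at most $4\lambda r$. So Lemma~\ref{lem:lattice} applies.

Inserting an isolated point increases $\alpha$ by $1$. The Mecke formula therefore gives
$$
\Cov(\alpha_n,\#\cP)=\lambda\int_{[0,n)^2}\E\big[\alpha(\cP\cup\{y\})-\alpha(\cP)\big]\,dy\ge\lambda e^{-\pi\lambda}n^2 .
$$
By the Cauchy-Schwarz inequality, $\V\alpha_n\ge\lambda e^{-2\pi\lambda}n^2$.
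\end{proof}

\begin{rem}
The proofs use in an essential way that the perimeter of a square is comparable to the square root of its area. In dimension $d\ge3$, the surface term $r^{d-1}$ exceeds the size $r^{d/2}$ of the fluctuations, and our argument does not apply.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.}, 130, 1990.

\bibitem{Alexander} K. S. Alexander. The RSW theorem for continuum percolation and the CLT for Euclidean minimal spanning trees. \emph{Ann. Appl. Probab.}, 6, 1996.

\bibitem{BHH} J. Beardwood, J. H. Halton, and J. M. Hammersley. The shortest path through many points. \emph{Proc. Cambridge Philos. Soc.}, 55, 1959.

\bibitem{BM} S. Bhowal and S. Mukherjee. Higher-order fluctuations of the log-partition function for Ising models on inhomogeneous random graphs. arXiv:2610.01298, 2026.

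\bibitem{ChaICM} S. Chatterjee. A short survey of Stein's method. In \emph{Proceedings of the International Congress of Mathematicians, Seoul}, Vol. IV, 2014.

\bibitem{Cha18} S. Chatterjee. On the decay of correlations in the random field Ising model. \emph{Comm. Math. Phys.}, 362, 2018.

\bibitem{Cha19} S. Chatterjee. Central limit theorem for the free energy of the random field Ising model. \emph{J. Stat. Phys.}, 175, 2019.

\bibitem{CKRZZ} A. Coja-Oghlan, D. Kaaser, M. Rolvien, P. Zakharov, and K. Zampetakis. Fluctuations of the Ising free energy on Erd\H{o}s-R\'enyi graphs. arXiv:2601.08590, 2026.

\bibitem{DHP} P. Dario, M. Harel, and R. Peled. Quantitative disorder effects in low-dimensional spin systems. \emph{Comm. Math. Phys.}, 405, 2024.

\bibitem{ES} B. Efron and C. Stein. The jackknife estimate of variance. \emph{Ann. Statist.}, 9, 1981.

\bibitem{KLS} Z. Kabluchko, M. L\"owe, and K. Schubert. Fluctuations for the partition function of Ising models on Erd\H{o}s-R\'enyi random graphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.

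\bibitem{Karp} R. M. Karp. Probabilistic analysis of partitioning algorithms for the traveling-salesman problem in the plane. \emph{Math. Oper. Res.}, 2, 1977.

\bibitem{KestenLee} H. Kesten and S. Lee. The central limit theorem for weighted minimal spanning trees on random points. \emph{Ann. Appl. Probab.}, 6, 1996.

\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{PY01} M. D. Penrose and J. E. Yukich. Central limit theorems for some graphs in computational geometry. \emph{Ann. Appl. Probab.}, 11, 2001.

\bibitem{PY05} M. D. Penrose and J. E. Yukich. Normal approximation in geometric probability. In \emph{Stein's Method and Applications}. Singapore University Press, 2005.

\bibitem{PS} K.-I. Prodromidis and A. Sly. Distribution of the magnetization of the critical Ising model on sparse random graphs. arXiv:2603.28702, 2026.

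\bibitem{Rhee91} W. T. Rhee. On the fluctuations of the stochastic traveling salesperson problem. \emph{Math. Oper. Res.}, 16, 1991.

\bibitem{Rhee94} W. T. Rhee. On the fluctuations of simple matching. \emph{Oper. Res. Lett.}, 16, 1994.

\bibitem{RT} W. T. Rhee and M. Talagrand. A sharp deviation inequality for the stochastic traveling salesman problem. \emph{Ann. Probab.}, 17, 1989.

\bibitem{Steele81} J. M. Steele. Complete convergence of short paths and Karp's algorithm for the TSP. \emph{Math. Oper. Res.}, 6, 1981.

\bibitem{SteeleBook} J. M. Steele. \emph{Probability Theory and Combinatorial Optimization}. SIAM, 1997.

\bibitem{WA} J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.}, 60, 1990.

\bibitem{Yukich} J. E. Yukich. \emph{Probability Theory of Classical Euclidean Optimization Problems}. Lecture Notes in Mathematics 1675. Springer, 1998.

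\end{thebibliography}

\end{document}
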